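\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Exceptional pins for distances, stars and products of sets on paraboloids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the two-set form of the pinned Falconer conjecture is false in every dimension $d\geq 3$. For $1\leq s<d/2$ we construct a compact set of dimension $s$ whose pinned distance set is Lebesgue null at every point of a set of dimension $d+1-s-2s/d>d-s$. The set of pins has equal Hausdorff and packing dimensions, so Liu's planar theorem on regular pins does not extend to higher dimensions. It also follows that the exceptional set estimate of Peres and Schlag is sharp up to $2s/d$. We prove an estimate in the opposite direction for stars with any number of pins, which shows that the correction has order $s/d$. We also determine the exact dimensional condition for $k$-stars when $s>(d+k)/2$, and for the linear part of a star for all $s>k$.
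\end{abstract}

\section{Introduction}
Iosevich, Pham, Pham and Shen \cite{IPPS} related distances in $\R^d$ to dot products on a paraboloid, and used this to show that a compact set of dimension greater than $\frac{d+k}{2}$ determines a positive measure of pinned $k$-simplices. Their main estimates, like most results on pinned configurations, concern two sets. One takes a set $E$ and a set of pins $F$, and asks for $y_1,\dots,y_k\in F$ such that the set of $k$-stars
\[
\Delta^k_y(E):=\{(|x-y_1|,\dots,|x-y_k|)\colon x\in E\}
\]
has positive Lebesgue measure. We write $\Delta_y(E)$ when $k=1$.

Falconer's conjecture \cite{Fal85}, whose unpinned form was recently proved in \cite{OAI} (see also \cite{ILLLR}), suggests that the right condition is
\begin{equation}\label{eq_natural}
\dim_H(E)>k\quad\text{and}\quad \dim_H(E)+\dim_H(F)>d,
\end{equation}
at least when $F$ does not concentrate on a hyperplane. The purpose of this paper is to find out when \eqref{eq_natural} is correct. It turns out to fail whenever $\dim_H(E)<d/2$.

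Throughout, an \emph{$s$-Frostman measure} is a compactly supported probability measure with $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r>0$. A measure is \emph{irreducible} if it vanishes on every hyperplane.

\subsection{Pinned distances and products of sets on paraboloids}
We first recall two results. The first is due to Peres and Schlag, and the second to Liu.

\begin{theorem}[\cite{PS}]\label{thm_PS}
If $E\subset\R^d$ is compact and $\dim_H(E)>1$, then
\[
\dim_H\{y\in\R^d\colon \cL^1(\Delta_y(E))=0\}\leq d+1-\dim_H(E).
\]
\end{theorem}

\begin{theorem}[\cite{Liu26}]\label{thm_Liu}
Let $E,F\subset\R^2$ be Borel sets with $\dim_H(E)>1$, $\dim_H(E)+\dim_H(F)>2$ and $\dim_H(F)=\dim_P(F)$. Then $\cL^1(\Delta_y(E))>0$ for some $y\in F$.
\end{theorem}

Condition \eqref{eq_natural} predicts that the term $+1$ in Theorem \ref{thm_PS} can be removed. By Liu's identity \cite{Liu19} and Mattila's estimate \cite{Mat87}, this is so when $\dim_H(E)>\frac{d+1}{2}$. Our main theorem shows that for small sets almost all of this term is needed.

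\begin{theorem}\label{thm_main}
Let $d\geq 3$ and $1\leq s<\frac d2$, and put
\[
t_*:=d+1-s-\frac{2s}{d}.
\]
There are compact sets $E,F\subset\R^d$ with $\dim_H(E)=s$ and $\dim_H(F)=\dim_P(F)=t_*$ such that
\[
\cL^1(\Delta_y(E))=0\quad\text{for every } y\in F.
\]
The set $F$ carries an irreducible measure which is $t$-Frostman for all $t<t_*$, and $E$ and $F$ may be placed in any two given cubes.
\end{theorem}

\begin{remark}
Since $s+t_*=d+1-2s/d>d$, condition \eqref{eq_natural} is insufficient for every $d\geq3$, and Theorem \ref{thm_Liu} is false in these dimensions. In $\R^3$, for instance, a set of dimension slightly above $1$ can have a regular set of bad pins of dimension close to $7/3$. For fixed $s$, the bound in Theorem \ref{thm_PS} is asymptotically sharp as $d\to\infty$.
\end{remark}

The mechanism is easy to see at one scale. Let $E$ be the $\delta$-neighborhood of $n^{-1}\Z^d$ in the unit cube, with $n^d=\delta^{-s}$. If $T$ is a multiple of $n^2$ and $y\in (n/T)\Z^d$, then $T(|x|^2-2x\cdot y)$ is an integer at every lattice point $x$. So $y$ is a bad pin as long as $T$ is much smaller than $1/\delta$. One value of $T$ gives about $\delta^{-(d-s)}$ pins, in agreement with \eqref{eq_natural}. But if $s<d/2$ there are about $\delta^{-(1-2s/d)}$ values of $T$, and different pins may use different ones. These pins are far from regular, and to obtain a regular set we carry out the construction digit by digit.

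The lattice sets are those of Falconer \cite{Fal85}. The use of many resonant frequencies is related to the examples of Luc\`a and Rogers \cite{LR} for spherical averages. Those examples limit the $L^2$ method, whereas here the distance sets themselves are null.

Let $P_d=\{(\overline x,|\overline x|^2)\in\R^d\colon|\overline x|\leq1\}$ and $\Pi_y(E)=\{x\cdot y\colon x\in E\}$. The correspondence of \cite{IPPS} transfers the example to the paraboloid.

\begin{corollary}\label{cor_paraboloid}
Let $d\geq4$ and $1\leq s<\frac{d-1}{2}$. There are compact sets $E,F\subset P_d$, of dimensions $s$ and $d-s-\frac{2s}{d-1}$, such that $\cL^1(\Pi_y(E))=0$ for every $y\in F$.
\end{corollary}

\subsection{Pinned stars and simplices}
The estimate of \cite{IPPS} for $k$-stars requires both sets to have dimension greater than $\frac{d+k}{2}$. For irreducible pins much less is needed.

\begin{theorem}\label{thm_stars}
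Let $1\leq k<s$. Let $\mu$ be an $s$-Frostman measure and $\nu$ an irreducible $t$-Frostman measure on $\R^d$. Assume that one of the following holds:
\begin{itemize}
\item[(i)] $t>d+1-s-\dfrac{s-k}{d}$;
\item[(ii)] $k\geq2$, $s>\dfrac{d+k}{2}$ and $t>d-s$.
\end{itemize}
Then for $\nu^k$-a.e.\ $(y_1,\dots,y_k)$, the pushforward of $\mu$ under $x\mapsto(|x-y_l|^2)_{l=1}^k$ is absolutely continuous.
\end{theorem}

\begin{remark}
Let $t_k(s)$ be the infimum of those $t$ for which this conclusion holds for all $\mu$ and $\nu$ as above. A set of stars is null as soon as one of its coordinate projections is null. Hence Theorem \ref{thm_main}, Theorem \ref{thm_stars} and Proposition \ref{prop_large} below give
\[
\frac{s-k}{d}\leq (d+1-s)-t_k(s)\leq\frac{2s}{d}\quad\Big(k<s<\frac d2\Big),
\qquad
t_k(s)=d-s\quad\Big(\frac{d+k}{2}<s<d\Big).
\]
For $k=1$ the upper bounds on $t_k(s)$ were known. They follow from \cite{Liu19,Mat87,DZ}, with the slightly better gain $\frac{s-1}{d-1}$ in (i).
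\end{remark}

The differences $|x-y_l|^2-|x-y_0|^2$ are affine functions of $x$. For them \eqref{eq_natural} is always correct, so the failure in Theorem \ref{thm_main} comes from the one quadratic coordinate of a star.

\begin{theorem}\label{thm_linear}
Let $\mu$ and $\nu$ be as in Theorem \ref{thm_stars}, with $1\leq k<s$ and $s+t>d$. Then for $\nu^{k+1}$-a.e.\ $(y_0,\dots,y_k)$, the pushforward of $\mu$ under $x\mapsto(x\cdot(y_l-y_0))_{l=1}^k$ is absolutely continuous. The conclusion can fail if $s+t<d$.
\end{theorem}

Taking the pins in $E$ itself gives the following by-product.

\begin{corollary}\label{cor_simplex}
Let $E\subset\R^d$ be compact.
\begin{itemize}
\item[(i)] If $k\geq2$ and $\dim_H(E)>\max\{k-1,\frac d2\}$, then for some $x_0\in E$ the set
\[
\big\{\big((x_i-x_0)\cdot(x_l-x_0)\big)_{1\leq i<l\leq k}\colon x_1,\dots,x_k\in E\big\}
\]
has positive Lebesgue measure. The threshold is sharp for $k\leq\frac d2+1$.
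\item[(ii)] If $\dim_H(E)>\max\{k,\frac{d^2+d+k}{2d+1}\}$, then for some $x_0\in E$ the set of $k$-simplices pinned at $x_0$ has positive Lebesgue measure.
\end{itemize}
\end{corollary}

For comparison with (ii), Borges, Ou and Pasquariello \cite{BOP} obtained the threshold $\frac{d^2+dk+k}{2d+1}$, and Pham, Shen and Xue \cite{PSX} obtained $d-1$ for $k=d-1$.

\begin{remark}
We do not settle the pinned Falconer conjecture, or the sharp threshold for simplices. In both problems the pins lie in $E$, and the gain $1-2s/d$ in Theorem \ref{thm_main} vanishes exactly at $s=d/2$. The exact value of $t_k(s)$ for $k<s\leq\frac{d+k}{2}$ also remains open.
\end{remark}

\textbf{Notation.} We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Constants never depend on the frequency $R$ or on the stage of a construction. We put $e(u)=e^{2\pi iu}$, and $\dim_P$ denotes packing dimension.

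Section \ref{sec_prelim} collects the results we quote. Section \ref{sec_connection} relates stars to the planes spanned by the pins. The positive results are proved in Sections \ref{sec_proofs} and \ref{sec_simplex}. Section \ref{sec_constructions}, which can be read on its own, contains the proof of Theorem \ref{thm_main} and the other examples.

\section{Preliminaries}\label{sec_prelim}
\subsection{Extension estimates}
For $f$ supported in a fixed bounded subset of $\R^d$, let
\[
\cE f(\xi,T)=\int f(x)\,e(-x\cdot\xi-T|x|^2)\,dx,
\]
and define $\cE\mu$ for a measure in the same way. We use the following theorem of Du and Zhang.

\begin{proposition}[Theorem 2.3, \cite{DZ}]\label{prop_DZ}
Let $0<\alpha\leq d+1$, and let $w$ be a measure on $B(0,R)\subset\R^{d+1}$ with $w(B(z,r))\leq r^\alpha$ for all $z$ and $r>0$. Then for every $\epsilon>0$,
\[
\int|\cE f|^2\,dw\lesssim_\epsilon R^{\frac{\alpha}{d+1}+\epsilon}\|f\|_2^2 .
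\]
\end{proposition}

We also need a spherical version of Mattila's estimate \cite{Mat87}.

\begin{lemma}\label{lem_sphere}
Let $n\geq2$, $0<\sigma<\frac{n-1}{2}$ and $c>0$. Let $\lambda$ be a measure on $S^n$ with $\lambda(B(\omega,r))\lesssim r^\sigma$. Suppose that $g\in L^2(S^n)$ is supported in $\{\theta\colon|\theta\cdot\omega|\leq1-c\}$ for $\lambda$-a.e.\ $\omega$. Then
\[
\int\int_{|\tau|\approx R}\Big|\int g(\theta)e(\tau\theta\cdot\omega)\,d\theta\Big|^2d\tau\,d\lambda(\omega)\lesssim_\epsilon R^{-\sigma+\epsilon}\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
Expand $g=\sum g_\ell$ in spherical harmonics. Let $C_\ell$ be the Gegenbauer polynomials for $S^n$, normalized by $C_\ell(1)=1$, and let $W(u)=(1-u^2)^{(n-2)/2}$. The $C_\ell$ are orthogonal for the weight $W$, and (see \cite{Szego})
\[
\int_{-1}^1 C_\ell^2\,W\approx(1+\ell)^{1-n},\qquad |C_\ell(\cos\varphi)|\lesssim(1+\ell\sin\varphi)^{-\frac{n-1}{2}} .
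\]
The projection onto harmonics of degree $\ell$ has kernel $C_\ell(\omega\cdot\omega')$ times a constant comparable to $(1+\ell)^{n-1}$. So Schur's test gives
\begin{equation}\label{eq_schur}
\int|g_\ell|^2\,d\lambda\lesssim(1+\ell)^{n-1-\sigma}\|g_\ell\|_2^2 .
\end{equation}
By the Funk--Hecke formula and the support condition, the pushforward of $g\,d\theta$ under $\theta\mapsto\theta\cdot\omega$ has density
\[
c_n\,\chi(u)W(u)\sum_\ell g_\ell(\omega)C_\ell(u),
\]
where $\chi\in C_0^\infty(-1,1)$ equals $1$ on $[-1+c,1-c]$. By Bernstein's inequality, the $m$-th derivative of $\chi WC_\ell$ is $O_m((1+\ell)^m)$. Hence the terms with $\ell\leq R^{1-\epsilon}$ contribute $O_N(R^{-N}\|g\|_2)$ to the Fourier transform at $|\tau|\approx R$. The remaining terms have squared $L^2$ norm $\lesssim\sum_{\ell>R^{1-\epsilon}}\ell^{1-n}|g_\ell(\omega)|^2$. Plancherel's theorem and \eqref{eq_schur} finish the proof.
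\end{proof}

\subsection{Radial projections}
We use the following special case of a theorem of Ren.

\begin{proposition}[Theorem 1.13, \cite{Ren}]\label{prop_Ren}
Let $1\leq m\leq n-1$ be an integer and $m-1<\sigma<\tau\leq m$. Let $\lambda_1,\lambda_2$ be $\tau$-Frostman measures on $\R^n$ with disjoint supports, which vanish on all $m$-planes. For every $\eta>0$ there are a constant $C$ and a set $B$ with $(\lambda_1\times\lambda_2)(B)\leq\eta$ such that
\[
\lambda_2\{p'\in\mathcal T\colon(p,p')\notin B\}\leq Cr^\sigma
\]
for every $p$ in the support of $\lambda_1$ and every $r$-tube $\mathcal T$ through $p$.
\end{proposition}

Ren's statement also excludes the pairs lying in a thin plate of large mass. By compactness there are no such plates here, once the thickness is small enough.

Write $\dim\lambda\geq\tau$ if $\lambda$ vanishes on all sets of Hausdorff dimension less than $\tau$. Equivalently, for each $\tau'<\tau$ we have $\sup_r r^{-\tau'}\lambda(B(p,r))<\infty$ at $\lambda$-a.e.\ $p$. For $p$ in the real projective space $\PP^n$, let $\pi_p$ be the projection from $p$ to $\PP^{n-1}$.

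\begin{lemma}\label{lem_radial}
Let $n\geq2$, and let $\lambda$ be an irreducible probability measure on $\PP^n$ with $\dim\lambda\geq\tau>0$. Then for $\lambda$-a.e.\ $p$, the measure $\pi_{p\sharp}\lambda$ is irreducible and $\dim\pi_{p\sharp}\lambda\geq\min\{\tau,n-1\}$.
\end{lemma}

\begin{proof}
Irreducibility is clear. Take $\sigma<\tau'<\min\{\tau,n-1\}$ in a common interval $(m-1,m]$. Up to a null set, $\PP^n\times\PP^n$ is covered by countably many products $A_1\times A_2$ of disjoint compact sets in a common affine chart, on which $\lambda$ is a multiple of a $\tau'$-Frostman measure. Apply Proposition \ref{prop_Ren} to each product with $\eta\to0$. For a.e.\ $p$, we find that $\lambda$-almost all of $\PP^n$ is covered by countably many pieces whose projections from $p$ satisfy a Frostman bound with exponent $\sigma$. Thus $\dim\pi_{p\sharp}\lambda\geq\sigma$. Now let $\sigma$ increase to $\min\{\tau,n-1\}$.
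\end{proof}

\section{Connection between stars and planes spanned by the pins}\label{sec_connection}
To a pin $y_l\in\R^d$ we attach the vector $Y_l=(-2y_l,1)\in\R^{d+1}$. Let $\rho_y$ be the pushforward of $\mu$ under $x\mapsto(|x-y_l|^2)_{l=1}^k$. Expanding the squares gives
\begin{equation}\label{eq_lift}
|\widehat{\rho_y}(u)|=|\cE\mu(u_1Y_1+\dots+u_kY_k)|,\qquad u\in\R^k .
\end{equation}
This is the lifting of \cite{IPPS}, in the form of a weighted extension problem as in \cite{BOP}. To control the weight we iterate Ren's theorem, following Bright, Ortiz and Zakharov \cite{BOZ}. Let $U_i$ be the span of $Y_1,\dots,Y_i$.

\begin{lemma}\label{lem_thin}
Let $\nu$ be an irreducible $t$-Frostman measure, $1\leq k\leq d$ and $0<\sigma<\min\{t,d-k+1\}$. Then $\nu^k$-almost all of $(\R^d)^k$ is covered by countably many bounded Borel sets $G$ with the following properties, where the constants depend on $G$.
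\begin{itemize}
\item[(a)] $|Y_1\wedge\dots\wedge Y_k|\gtrsim1$ on $G$.
\item[(b)] Fix any $k-1$ of the pins, and let $U$ be the span of their vectors. Restrict $\nu$ to the corresponding section of $G$ and project it to $\PP(U^\perp)$. The resulting measure gives mass $\lesssim r^\sigma$ to every $r$-ball.
\item[(c)] $\nu^k\{y\in G\colon\dist(z,U_k)\leq\delta|z|\}\lesssim\delta^\sigma$ for all $z\in\R^{d+1}\setminus\{0\}$ and $\delta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q_i$ be the orthogonal projection onto $U_i^\perp$, and let $\nu_i$ be the image of $\nu$ in $\PP(U_i^\perp)\simeq\PP^{d-i}$. It depends on $y_1,\dots,y_i$. By Lemma \ref{lem_radial} and induction, for $0\leq i\leq k-1$ and a.e.\ $(y_1,\dots,y_i)$, the measure $\nu_i$ is irreducible and $\dim\nu_i\geq\min\{t,d-i\}$.

Fix $\sigma<\sigma_1<\min\{t,d-k+1\}$. Let $G_i(K)$ be the set of $i$-tuples in the support of $\nu$ such that
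\[
|Y_1\wedge\dots\wedge Y_i|\geq K^{-1}\quad\text{and}\quad \nu_{i-1}\big(B([Q_{i-1}Y_i],r)\big)\leq Kr^{\sigma_1}\ \text{ for all } r>0 .
\]
Then $\nu^i(G_i(K))\to1$ as $K\to\infty$. Let $G$ consist of the $k$-tuples whose ordered subtuples of each length $i$ all lie in $G_i(K)$. As $K$ runs over the integers, these sets cover almost every tuple. Property (a) is immediate. Property (b) follows because a ball which meets the projected section is contained in a ball of twice the radius centered on it.

For (c), observe that
\[
\dist(z,U_i)=\dist(z,U_{i-1})\,\sin\angle(Q_{i-1}z,Q_{i-1}Y_i).
\]
Fix $y_1,\dots,y_{i-1}$. As in (b), and since $\sigma<\sigma_1$, the integral of $(\sin\angle)^{-\sigma}$ over those $y_i$ with $(y_1,\dots,y_i)\in G_i(K)$ is $O(1)$. Integrating in $y_k,\dots,y_1$ in turn gives $\int_G\dist(z,U_k)^{-\sigma}\,d\nu^k\lesssim|z|^{-\sigma}$, which implies (c).
\end{proof}

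Let $w_R$ be the pushforward of $du\,d\nu^k(y)$ on $\{R\leq|u|\leq2R\}\times G$ under $(u,y)\mapsto\sum u_lY_l$. By (a), it is supported where $|z|\approx R$.

\begin{lemma}\label{lem_reduction}
Let $\mu$ be an $s$-Frostman measure supported in a bounded open set $\Omega$. Suppose that for some $\gamma>d-s$,
\begin{equation}\label{eq_goal}
\int|\cE f|^2\,dw_R\lesssim R^{-\gamma}\|f\|_2^2\qquad\text{for all }R\geq1\text{ and }f\in L^2(\Omega).
\end{equation}
Then $\rho_y\in L^2$ for $\nu^k$-a.e.\ $y\in G$.
\end{lemma}

\begin{proof}
Lift $\mu$ to the paraboloid in $\R^{d+1}$, and convolve it with a nonnegative bump function of integral $1$ at scale $c/R$, where $c$ is small. The resulting function $\Phi$ satisfies $\|\Phi\|_1=1$ and $\|\Phi\|_\infty\lesssim R^{d+1-s}$. On the support of $w_R$ we have $|\cE\mu|\leq2|\widehat\Phi|$.

Put $f_h(x)=\Phi(x,|x|^2+h)$. This function is supported in $\Omega$ and vanishes unless $|h|\lesssim1/R$. Also $|\widehat\Phi|\leq\int|\cE f_h|\,dh$. By \eqref{eq_lift}, Cauchy--Schwarz and \eqref{eq_goal},
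\[
\int_G\int_{R\leq|u|\leq2R}|\widehat{\rho_y}(u)|^2\,du\,d\nu^k\lesssim R^{-1-\gamma}\int\|f_h\|_2^2\,dh=R^{-1-\gamma}\|\Phi\|_2^2\lesssim R^{d-s-\gamma}.
\]
Summing over dyadic $R$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm_stars} and \ref{thm_linear}}\label{sec_proofs}
\subsection{Proof of Theorem \ref{thm_stars}(i)}
Since $s>k$, we can choose $\sigma$ with
\[
d+1-s-\frac{s-k}{d}<\sigma<\min\{t,d-k+1\}.
\]
Let $G$ be one of the sets in Lemma \ref{lem_thin}, and let $|z|\approx R$. For $y\in G$, the set of $u$ with $|\sum u_lY_l-z|\leq r$ has measure $\lesssim r^k$, and it is empty unless $\dist(z,U_k)\leq r$. Property (c) therefore gives
\[
w_R(B(z,r))\lesssim R^{-\sigma}r^{\sigma+k}.
\]
The same bound follows for all balls, because $w_R$ is supported where $|z|\approx R$ and has total mass $\lesssim R^k$. By Proposition \ref{prop_DZ}, estimate \eqref{eq_goal} holds for every $\gamma<\sigma-\frac{\sigma+k}{d+1}$. Our lower bound on $\sigma$ says exactly that this number exceeds $d-s$. Lemma \ref{lem_reduction} now applies. \qed

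\subsection{Proof of Theorem \ref{thm_stars}(ii)}
Choose $\sigma$ with $d-s<\sigma<\min\{t,\frac{d-k}{2}\}$. The measure $\mu$ vanishes on $(k-1)$-planes, so for $(\mu\times\nu^k)$-a.e.\ $(x,y)$ the point $x$ lies outside the affine span of the pins. Cover these pairs by countably many products of small balls, and restrict $\mu$ and $G$ accordingly. We may then assume that the open set $\Omega$ stays at distance $\gtrsim1$ from the affine span of every $y\in G$. It suffices to prove \eqref{eq_goal} for every $\gamma<\sigma$.

Some coordinate of $u$ has size comparable to $R$. Since (b) is symmetric in the pins, we may assume that it is $u_k$. Fix $y_1,\dots,y_{k-1}$, let $A$ be their affine span, and put $n=d-k+1\geq2$. Write
\[
x=a+r\theta,\qquad y_k=a_k+h\omega,
\]
where $a,a_k\in A$ and $\theta,\omega$ belong to the unit sphere $S^n$ orthogonal to $A$. For $x\in\Omega$ and $y\in G$ we have $r\approx h\approx1$ and $|\theta\cdot\omega|\leq1-c$, for some $c>0$.

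The numbers $|x-y_l|^2$ with $l<k$ depend only on $(a,r)$. They determine $(a,r)$, and the Jacobian of this change of variables is comparable to $1$. Moreover,
\[
|x-y_k|^2=|a-a_k|^2+r^2+h^2-2rh\,\theta\cdot\omega .
\]
Apply Plancherel's theorem in $u_1,\dots,u_{k-1}$ and put $\tau=2rhu_k$. This gives
\[
\int_{|u_k|\approx R}\int_{\R^{k-1}}\Big|\cE f\Big(\sum u_lY_l\Big)\Big|^2du
\lesssim\iint_{r\approx1}\int_{|\tau|\approx R}\Big|\int f(a+r\theta)e(\tau\theta\cdot\omega)\,d\theta\Big|^2d\tau\,da\,dr .
\]
The line through $\omega$ corresponds to the image of $Y_k$ in $\PP(U_{k-1}^\perp)$, under a uniformly bi-Lipschitz identification. So by (b), the distribution $\lambda$ of $\omega$, as $y_k$ ranges over the section of $G$, satisfies $\lambda(B(\omega,\varrho))\lesssim\varrho^\sigma$. Since $\sigma<\frac{n-1}{2}$, Lemma \ref{lem_sphere} applies for each $(a,r)$. Integrating in $a$, $r$ and $y_1,\dots,y_{k-1}$ gives \eqref{eq_goal}. \qed

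\subsection{Proof of Theorem \ref{thm_linear}}
Choose $\sigma$ with $d-s<\sigma<\min\{t,d-k\}$, and apply Lemma \ref{lem_thin} to the $k+1$ pins $y_0,\dots,y_k$. The Fourier transform of the pushforward at $u$ is $\widehat\mu(\eta)$, where $\eta=\sum u_l(y_l-y_0)$. Let $w$ be the distribution of $\eta$ under $du\,d\nu^{k+1}$ on $\{R\leq|u|\leq2R\}\times G$.

The vector $(-2\eta,0)$ lies in the span of $Y_0,\dots,Y_k$. By (a) and (c), every unit ball therefore has $w$-measure $\lesssim R^{-\sigma}$. Since $\mu$ has compact support, $|\widehat\mu|^2$ is bounded by its convolution with a rapidly decaying function. Hence
\[
\int|\widehat\mu|^2\,dw\lesssim R^{-\sigma}\int_{|\eta|\lesssim R}|\widehat\mu(\eta)|^2\,d\eta+R^{-1}\lesssim R^{d-s-\sigma}+R^{-1}.
\]
This is summable over dyadic $R$. The last assertion of the theorem is Proposition \ref{prop_large}(ii). \qed

\section{Proof of Corollary \ref{cor_simplex}}\label{sec_simplex}
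Let $\mu$ be an $s$-Frostman measure on $E$, with $s$ above the stated threshold. Restrict $\mu$ to an affine subspace of smallest dimension $d'$ among those of positive measure, and normalize it. The new measure is irreducible in that subspace, and $s\leq d'\leq d$. The thresholds do not increase when $d$ is replaced by $d'$ or when $k$ is decreased. So we may assume that $\mu$ is irreducible, and we take $\nu=\mu$.

Choose $x_0,x_1,\dots,x_k$ independently according to $\mu$, and consider the coordinates which $x_i$ adds to those of $x_0,\dots,x_{i-1}$.

In (i) these are $(x_i-x_0)\cdot(x_l-x_0)$ for $1\leq l<i$. By Theorem \ref{thm_linear}, their joint law is absolutely continuous for a.e.\ $(x_0,\dots,x_{i-1})$.

In (ii) they are $|x_i-x_l|^2$ for $0\leq l<i$. The same conclusion follows from Theorem \ref{thm_stars}(i), whose hypothesis for $s=t$ and $i$ pins reads $s>\frac{d^2+d+i}{2d+1}$.

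By Fubini's theorem and induction on $i$, the joint law of all the coordinates is absolutely continuous for a.e.\ $x_0$. This proves both statements. The sharpness in (i) follows from Falconer's lattice sets \cite{Fal85}, for which the set of all products $(x_1-x_0)\cdot(x_2-x_0)$ is null. \qed

\section{Constructions and sharpness}\label{sec_constructions}
We begin with a standard mass distribution argument.

\begin{lemma}\label{lem_cantor}
Let $0<\tau<d$. Let $K_0\supset K_1\supset\cdots$, where $K_i$ is a union of $N_i=\delta_i^{-\tau+o(1)}$ closed cubes of side $\delta_i\to0$ with disjoint interiors. Suppose that all cubes of $K_{i-1}$ contain the same number of cubes of $K_i$. Suppose also that this number is at least $\gamma_i(\delta_{i-1}/\varrho_i)^d$ and that the centers are $\varrho_i$-separated, where $\varrho_i\geq\delta_i$ and $\gamma_i=\delta_{i-1}^{o(1)}$.

Then $\bigcap K_i$ has Hausdorff dimension $\tau$, and the measure which gives mass $1/N_i$ to each cube of $K_i$ is $\tau'$-Frostman for all $\tau'<\tau$. This measure is irreducible if $\varrho_i/(\gamma_i\delta_{i-1})\to0$.
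\end{lemma}

\begin{proof}
The covers $K_i$ give the upper bound for the dimension. If $\delta_i\leq r\leq\delta_{i-1}$, an $r$-ball has mass
\[
\lesssim N_i^{-1}\max\{1,r/\varrho_i\}^d\leq\max\big\{N_i^{-1},\ \gamma_i^{-1}N_{i-1}^{-1}(r/\delta_{i-1})^d\big\}\lesssim r^{\tau'}.
\]
Inside each cube of $K_{i-1}$, a hyperplane meets $O((\delta_{i-1}/\varrho_i)^{d-1})$ cubes of $K_i$. So it has mass $O(\varrho_i/(\gamma_i\delta_{i-1}))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
We construct decreasing sequences $E_j$ and $F_j$ of finite unions of closed dyadic cubes, and put $E=\bigcap E_j$ and $F=\bigcap F_j$. We start at a large index $j$, with one dyadic cube inside each of the two given cubes. Suppose that $E_{j-1}$ and $F_{j-1}$ consist of cubes of side $\delta=\delta_{j-1}$. Put
\[
L=j,\qquad J=j^2,\qquad K=2^j.
\]
Let $n$ be a power of $2$ which is very large in terms of $j$ and all earlier choices. Let $q$ be the power of $2$ with $n^{d/s}\leq q<2n^{d/s}$, and put
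\[
M=\frac{q}{Kn^2},\qquad g=\frac{1}{nMq^{L-1}}=Knq^{-L},\qquad\delta_j=q^{-J}.
\]
Since $s<d/2$, the number $M$ is a large integer. Since $s\geq1$, we have $Mn^{-d}\to0$ as $n\to\infty$.

\textbf{Step 1: the set $E_j$.} Consider the points
\begin{equation}\label{eq_x}
x=\sum_{i=0}^{J-L}\frac{a_i}{nq^i},
\end{equation}
where $a_0\in\Z^d$ is such that $a_0/n+[0,1/n]^d\subset E_{j-1}$, and $a_i\in\{0,\dots,n-1\}^d$ for $i\geq1$. Let $E_j$ be the union of the cubes $x+[0,\delta_j]^d$.

We apply Lemma \ref{lem_cantor} with one generation for each digit. For $i<J-L$, the partial sums up to $a_i$ define $q^{s(i+1)+o(1)}$ cubes of side $q^{-i-1}$. The last generation has $q^{s(J-L+1)+o(1)}=\delta_j^{-s+o(1)}$ cubes, because $L/J\to0$. In each generation the children occupy a full grid in their parent. Hence $\dim_H(E)=s$.

\textbf{Step 2: the leading digits of the pins.} Number the binary places between the scales $\delta/4$ and $g$. Choose a set $D$ of these places which contains the first $j$ of them and, for every $i$, contains $\frac{t_*}{d}i+O(j)$ of the first $i$. Let $P\subset g\Z^d\cap[0,\delta/4)^d$ consist of the points whose coordinates have nonzero binary digits only in $D$. For dyadic $r\in[g,\delta]$, the set $P$ is equally divided among $2^{O(j)}(\delta/r)^{t_*}$ dyadic cubes of side $r$.

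Call $y\in g\Z^d$ \emph{admissible} if
\begin{equation}\label{eq_admissible}
\dist(mny,\Z^d)\geq\frac1n\qquad\text{for all integers }0<m<M .
\end{equation}
For a cube $v_0+[0,\delta]^d$ of $F_{j-1}$, choose $v$ uniformly at random in $g\Z^d\cap(v_0+[\delta/4,\delta/2)^d)$. Fix $p\in P$ and $0<m<M$. Since $1/n$ divides $\delta/4$, the point $mn(p+v)$ is uniformly distributed modulo $\Z^d$ on a cubic grid of mesh at most $Mng=q^{1-L}<1/n$. Thus $p+v$ fails to be admissible with probability $O(Mn^{-d})<\frac12$.

We can therefore choose $v$ so that at least half of the points of $P+v$ are admissible, and we keep exactly half of them. Doing this in every cube of $F_{j-1}$ gives a $g$-separated set. We call its elements the points of \emph{level $L$}.

\textbf{Step 3: the remaining digits.} For a point $y_L$ of level $L$, put
\[
T_L=n^2Mq^{J-1}=\frac{q^J}{K},\qquad\xi_L=T_Ly_L\in nq^{J-L}\Z^d .
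\]
For $L\leq i<J$, define recursively
\begin{equation}\label{eq_digits}
(T_{i+1},\xi_{i+1})=(T_i,\xi_i)+q^{J-1-i}(n^2m,\,nb),\qquad y_{i+1}=\frac{\xi_{i+1}}{T_{i+1}},
\end{equation}
for all choices of $m\in\{0,\dots,M-1\}$ and $b\in\{0,\dots,nM-1\}^d$. The points $y_{i+1}$ are the children of $y_i$, and have level $i+1$. We have $T_i=T_L(1+O(q^{-L}))$ and
\[
y_{i+1}-y_i=\frac{q^{J-1-i}\,n\,(b-mny_i)}{T_{i+1}} .
\]
It follows that all descendants of $y_i$ lie within $O(q^{-i})$ of $y_i$, and that
\[
y_{i+1}=y_i+q^{-i}\,\frac{b-mny_L}{nM}+O(q^{-i-L}).
\]
By \eqref{eq_admissible}, the vectors $b-mny_L$ are $1/n$-separated. Since $n^2M=q/K$, different children of $y_i$ are at distance at least $\frac12Kq^{-i-1}$. As $K$ is large, induction shows that all points of level $i$ are $\frac14Kq^{-i}$-separated. The number of children of each point is
\begin{equation}\label{eq_children}
M(nM)^d=2^{O(j)}q^{s+(d+1)(1-2s/d)}=2^{O(j)}q^{t_*}.
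\end{equation}
For each point of level $J$ choose a dyadic cube of side $\delta_j$ containing it, and let $F_j$ be the union of these cubes. They are disjoint. They lie in $F_{j-1}$, because the points of level $L$ are at distance at least $\delta/4$ from the boundaries of the cubes of $F_{j-1}$.

\textbf{Step 4: the dimension of $F$.} Every cube of $F_{j-1}$ contains the same number of cubes of $F_j$. Let $\nu$ be the measure on $F$ which gives equal mass to the $N_j$ cubes of $F_j$. By Step 2 and \eqref{eq_children}, if $n$ is large enough then the number of points of level $i$ is $q^{t_*i+O(1)}$ for $L\leq i\leq J$. In particular, $N_j=\delta_j^{-t_*+o(1)}$.

We claim that $F$ is covered by $r^{-t_*+o(1)}$ balls of radius $r$, and that every $r$-ball has $\nu$-measure at most $r^{t_*+o(1)}$, as $r\to0$.

If $g\leq r\leq\delta_{j-1}$, Step 2 gives the bounds
\[
2^{O(j)}N_{j-1}(\delta_{j-1}/r)^{t_*}\qquad\text{and}\qquad2^{O(j)}N_{j-1}^{-1}(r/\delta_{j-1})^{t_*},
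\]
and $2^{j}=\delta_{j-1}^{-o(1)}$. If $\delta_j\leq r\leq g$, choose $i\in[L,J]$ with $r=q^{-i+O(1)}$. The points of level $i$ are separated, and their descendants carry equal masses. This gives the bounds $q^{t_*i+O(1)}$ and $q^{-t_*i+O(1)}$, and $q=r^{-o(1)}$ because $i\geq j$. The claim follows. Hence $\dim_H(F)=\dim_P(F)=t_*$, and $\nu$ is $t$-Frostman for all $t<t_*$.

Finally, $D$ contains the first $j$ places. So $P$ is equally divided among the $2^{dj}$ congruent subcubes of $[0,\delta/4)^d$, and the $O(g)$-neighborhood of a hyperplane meets a proportion $O(2^{-j})$ of them. Thus every hyperplane has $\nu$-measure $O(2^{-j})$ for all $j$, and $\nu$ is irreducible.

\textbf{Step 5: the distance sets.} Let $x$ be as in \eqref{eq_x}, and let $(T,\xi)=(T_J,\xi_J)$. By \eqref{eq_digits},
\[
T=\sum_{l=0}^{J-1}n^2m_lq^l,\qquad\xi=\xi_L+\sum_{l=0}^{J-1}nb_lq^l,
\]
with integers $0\leq m_l\leq M$ and integer vectors $|b_l|\lesssim nM$. The product $\xi_L\cdot x$ is an integer, since $\xi_L\in nq^{J-L}\Z^d$. Therefore, modulo $1$,
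\[
T|x|^2-2\xi\cdot x\equiv\sum_{l,i,i'}m_l\,(a_i\cdot a_{i'})\,q^{l-i-i'}-2\sum_{l,i}(b_l\cdot a_i)\,q^{l-i}.
\]
A term with a nonnegative power of $q$ is an integer. Every other term is $O(n^2M/q)=O(1/K)$. Hence
\[
T|x|^2-2\xi\cdot x\in\Z+O(J^3/K).
\]
Now let $y\in F$. There is a pair $(T,\xi)$ as above with $|y-\xi/T|\lesssim\delta_j$. Every $x'\in E$ lies within $O(\delta_j)$ of a point \eqref{eq_x}, and $T\delta_j\lesssim1/K$. It follows that
\[
T\big(|x'-y|^2-|y|^2\big)\in\Z+O(J^3/K)\qquad\text{for all }x'\in E .
\]
So the bounded set $\{|x'-y|^2\colon x'\in E\}$ has Lebesgue measure $O(J^3/K)=O(j^62^{-j})$. Letting $j\to\infty$ shows that it is null, and hence so is $\Delta_y(E)$. \qed

\subsection{Proof of Corollary \ref{cor_paraboloid}}
For $x,y\in P_d$ with $\overline y\neq0$, put $y'=-\overline y/(2|\overline y|^2)$. Then
\[
x\cdot y=|\overline y|^2\,|\overline x-y'|^2-\tfrac14 .
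\]
Apply Theorem \ref{thm_main} in $\R^{d-1}$, with the first set inside the unit ball and the second outside it. Lift the first set to $P_d$ by $\overline x\mapsto x$ and the second by $y'\mapsto y$. Both maps are bi-Lipschitz on these sets, and the displayed identity shows that each $\Pi_y(E)$ is null. \qed

\subsection{Sharpness of Theorem \ref{thm_stars}(ii) and Theorem \ref{thm_linear}}
\begin{proposition}\label{prop_large}
Let $0<s<d$. In each of the following cases there are compact sets $E$ and $F$, of dimensions $s$ and $d-s$, which carry irreducible Frostman measures of all smaller exponents and have the stated property.
\begin{itemize}
\item[(i)] If $s>d/2$: the set $\Delta_y(E)$ is null for every $y\in F$.
\item[(ii)] For any $s$: the set $\{x\cdot(y-y')\colon x\in E\}$ is null for all $y,y'\in F$.
\end{itemize}
\end{proposition}

\begin{proof}
At stage $j$, take a very small dyadic $\delta=\delta_j$ and a power of two $n\approx\delta^{-s/d}$, and put $K=2^j$ and $T=1/(K\delta)$. Inside the cubes of the previous stage, keep the $\delta$-cubes with corners in $n^{-1}\Z^d$ for $E$, and those with corners in $(n/T)\Z^d$ for $F$. Then $Tx\cdot y\in\Z+O(1/K)$ for all $x\in E$ and $y\in F$. Together with Lemma \ref{lem_cantor}, this proves (ii).

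For (i) we thin out $E$. Since $s>d/2$, the number $H=n^2/T$ is an integer, and $H/n=nK\delta$ is as small as we wish. The value of $T|a/n|^2=|a|^2/H$ modulo $1$ depends only on $a$ modulo $H$. Choose an arc $I\subset\R/\Z$ of length $1/K$ which contains this value for a proportion at least $1/K$ of the residues, and keep only the corresponding corners $a/n$. Lemma \ref{lem_cantor} still applies, now with $\gamma_j=2^{-j}$. For $x\in E$ and $y\in F$, the number $T(|x-y|^2-|y|^2)$ lies within $O(1/K)$ of $I$ modulo $1$. So the squared distances from $y$ form a set of measure $O(2^{-j})$ for every $j$.
\end{proof}

\end{document}
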